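\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\s}{\sigma}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\dt}{\partial_t}
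\newcommand{\les}{\lesssim}
\newcommand{\cj}{\overline}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nb}[1]{\llbracket #1\rrbracket}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quasi-Gaussian stationary measures for the stochastic NLS]
{Quasi-Gaussian stationary measures for the weakly damped stochastic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation on $\T^d$ with linear damping and a sufficiently regular additive noise of spatial covariance $(1-\Delta)^{-s}$. For $d\le 3$, every energy-subcritical odd power, and arbitrary strength of the damping and the noise, we prove that its stationary measure is equivalent to the Gaussian stationary measure of the linear equation, with finite relative entropy in both directions. For $d\ge4$, no stationary measure has finite entropy relative to this Gaussian measure. The proof brings the normal form energies and weighted Gaussian measures of quasi-invariance theory to the stationary Fokker--Planck equation.
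\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{SEC:1}

\subsection{Main results}

This paper concerns the steady state of the damped and randomly forced nonlinear Schr\"odinger equation (NLS) on $\T^d=(\R/2\pi\Z)^d$:
\begin{equation}\label{NLS}
du=\big(i\Delta u-i\lambda|u|^{2k}u-\g u\big)dt+\sqrt{2\g}\,\jb{\nabla}^{-s}dW .
\end{equation}
Here $k\in\N$, $\lambda,\g>0$, $\jb{\,\cdot\,}=(1+|\cdot|^2)^{1/2}$, and $W=\sum_{n\in\Z^d}\beta_n(t)e^{in\cdot x}$, where the $\beta_n$ are independent complex Brownian motions with $\E|\beta_n(t)|^2=t$. Multiplying $u$ by a constant shows that every noise amplitude is covered.

For $\lambda=0$, the stationary measure is the Gaussian measure $\mu_s$, formally $Z^{-1}e^{-\|u\|_{H^s}^2}du$. It is the law of
\begin{equation*}
\sum_{n\in\Z^d}\frac{g_n}{\jb{n}^s}e^{in\cdot x},
\end{equation*}
where the $g_n$ are independent complex Gaussian variables with $\E|g_n|^2=1$. It lives on $H^\s(\T^d)$ exactly when $\s<s-\frac d2$.

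For $\lambda>0$, no formula is available, and the literature has concentrated on existence, uniqueness and mixing. Debussche and Odasso \cite{DO} treated the one-dimensional cubic equation, and Brze\'zniak, Ferrario, and Zanella \cite{BFZ} treated large damping on $\R^d$, $d\le3$. Recent mixing results include \cite{CXZZ} for bounded noise on the circle, \cite{NP} on the line, and \cite{LLS} for the three-dimensional cubic equation with degenerate noise. We ask what the stationary measure looks like. Is it \emph{quasi-Gaussian}, that is, does it have the same null sets as $\mu_s$?

For parabolic equations, this question was studied by Mattingly and Suidan \cite{MS}, and it was answered for the two-dimensional Navier--Stokes equations by Coe, Hairer, and Tolomeo \cite{CHT}. These works use parabolic smoothing to identify the null sets of the transition probabilities. There is no such smoothing in \eqref{NLS}. Even for $\lambda=0$, every transition probability is singular with respect to $\mu_s$, since its covariance is $1-e^{-2\g t}$ times that of $\mu_s$. For dispersive equations, the closest result we know is that of Forlano and Tolomeo \cite{FT}. They showed, for the two-dimensional stochastic cubic wave equation, that the Gaussian measure is quasi-invariant at each finite time. Such a statement does not pass to the limit $t\to\infty$. To our knowledge, the question has remained open for \eqref{NLS} in every dimension.

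We answer it for all the energy-subcritical odd powers:
\begin{equation}\label{sub}
d\in\{1,2\}\ \text{ and }\ k\in\N,\qquad\text{or}\qquad d=3\ \text{ and }\ k=1 .
\end{equation}
We write $\Ent(\rho\,|\,\nu)=\int\log\frac{d\rho}{d\nu}\,d\rho$ if $\rho\ll\nu$, and $\Ent(\rho\,|\,\nu)=\infty$ otherwise.

\begin{theorem}\label{THM:1}
Assume \eqref{sub}, and let $s>\max(2d,\frac52)$ and $\lambda,\g>0$. Then the unique stationary measure $\rho$ of \eqref{NLS} on $H^1(\T^d)$ is equivalent to $\mu_s$. Moreover,
\[
\Ent(\rho\,|\,\mu_s)<\infty\qquad\text{and}\qquad\Ent(\mu_s\,|\,\rho)<\infty .
\]
\end{theorem}

Thus, however weak the damping, the small scales of the steady state are those of the linear equation.

\begin{corollary}\label{COR:1}
Under the hypotheses of Theorem \ref{THM:1}, the following hold.
\begin{itemize}
\item[(i)] $\mu_s$ is quasi-invariant under the Markov semigroup of \eqref{NLS}.
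\item[(ii)] The total variation distance between the laws of $(\widehat u(n))_{|n|>L}$ under $\rho$ and under $\mu_s$ tends to $0$ as $L\to\infty$.
\item[(iii)] The spectrum satisfies $\sum_{n\in\Z^d}\big(\jb{n}^{2s}\int|\widehat u(n)|^2d\rho-1\big)^2<\infty$.
\end{itemize}
\end{corollary}

The entropy bound fails in every higher dimension.

\begin{theorem}\label{THM:2}
Let $d\ge4$, $k\in\N$, $s>2d$, $\lambda,\g>0$, and $\frac{2s}{3}+\frac d6<\s<s-\frac d2$. If $\rho$ is the law of a stationary solution to \eqref{NLS} with continuous paths in $H^\s(\T^d)$, then $\Ent(\rho\,|\,\mu_s)=\infty$.
\end{theorem}

Our starting point is the theory of quasi-invariant measures for deterministic Hamiltonian PDEs, begun by Tzvetkov \cite{Tz}. In \cite{OTz,OST}, the $H^s$-energy is corrected by normal form reductions, and the corrections define a weighted Gaussian measure that is nearly invariant. Oh and Seong \cite{OS} combined such corrections with the local argument of Planchon, Tzvetkov, and Visciglia \cite{PTV}, so that no conserved cutoff is needed. We apply this idea of \cite{OS} to the stationary Fokker--Planck equation of a Galerkin truncation of \eqref{NLS}.

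There are two steps. First, the Fisher information of the truncated stationary measure is a multiple of the mean of $Q$, the derivative of the $H^s$-energy along the Hamiltonian flow. For perturbations of an Ornstein--Uhlenbeck process by a drift in the Cameron--Martin space, such an identity and the logarithmic Sobolev inequality are a classical route to absolute continuity \cite{Sh,BR}; see also \cite{GK} for relative entropy in a perturbed KPZ equation. Our drift is not in the Cameron--Martin space, and $Q$ has size $M^{d/2}$ at frequency $M$. Stationarity, however, allows us to replace the $H^s$-energy by a modified energy, which reduces this size to $M^{(d-4)/2}$. Unlike in \cite{OS}, we have no pointwise bound on the remainder. Instead, it is a quadratic form in the high modes when the low modes are frozen, and so the entropy itself absorbs it. This gives $\rho\ll\mu_s$.

Second, we cut off each dyadic correction so that their sum is bounded. The resulting weighted Gaussian measure satisfies a Poincar\'e inequality and is stationary up to an error in $L^2$. A logarithmic estimate in the spirit of Moser then gives $\mu_s\ll\rho$.

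\begin{remark}
For the deterministic NLS, Sun and Tzvetkov \cite{ST} proved quasi-invariance of $\mu_s$ on $\T^3$ by a normal form reduction; see also \cite{TV} for $\T^2$. The vanishing in \eqref{cancel} below is a version of the cancellation of pairings found in \cite{ST}. A dimensional obstruction to quasi-invariance for the deterministic flow was obtained by Coe \cite{Coe}.
\end{remark}

\begin{remark}
We prove existence and uniqueness of $\rho$ in Section \ref{SEC:app}, because we need to know that the Galerkin measures converge to it. That part follows the coupling methods of \cite{DO,HMS,KS}, and we do not regard it as the contribution of this paper.
\end{remark}

\begin{remark}
We do not claim that the lower bound on $s$ is optimal. Theorem \ref{THM:2} asserts neither the existence of a stationary solution for $d\ge4$ nor mutual singularity.
\end{remark}

\subsection{Organization}
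Section \ref{SEC:not} fixes the notation and recalls some Gaussian estimates. Section \ref{SEC:pf} deduces Theorem \ref{THM:1} from two properties of the truncated dynamics and an energy estimate. The former are proved in Section \ref{SEC:app}. The energy estimate and Theorem \ref{THM:2} are proved in Section \ref{SEC:NF}.

\section{Notations}\label{SEC:not}

The torus has total measure one. We write $\|\cdot\|_q$ for the norm of $L^q(\T^d)$, $u_n$ for the Fourier coefficients of $u$, and
\[
\Lambda=\jb{\nabla},\qquad S(t)=e^{it\Delta},\qquad F(z)=\lambda|z|^{2k}z,\qquad \mu=\mu_s .
\]
For $L>0$, $\Pi_L$ is the projection onto the frequencies $|n|\le L$. The letters $M,N,J$ denote elements of $\{1,2,4,\dots\}$. We set $E_N=\Pi_NL^2$ and $\mu_N=(\Pi_N)_*\mu$. Since $s>\max(2d,\frac52)$, we can fix $\s$ with
\begin{equation}\label{sig}
2\le\s<s-\tfrac d2,\qquad \dl:=3\s-2s-\tfrac d2>0 .
\end{equation}
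This forces $\s>\frac{3d}2$, and the exponent $\s$ in Theorem \ref{THM:2} satisfies \eqref{sig}. We put $\nb{u}=1+\|u\|_{H^\s}$. Constants may depend on $d,k,s,\s,\lambda,\g$, but never on $M,N,J$. The letter $D$ denotes a large exponent depending only on $k$.

With $\partial_n=\partial/\partial u_n$ and $\bar\partial_n=\partial/\partial\cj{u_n}$, the Ornstein--Uhlenbeck operator of $\mu_N$ and its carr\'e du champ are
\[
\LL=\sum_{|n|\le N}\big(2\jb{n}^{-2s}\partial_n\bar\partial_n-u_n\partial_n-\cj{u_n}\,\bar\partial_n\big),\qquad
\Gamma(\varphi,\psi)=\sum_{|n|\le N}\jb{n}^{-2s}\big(\partial_n\varphi\,\bar\partial_n\psi+\bar\partial_n\varphi\,\partial_n\psi\big),
\]
and $\Gamma(\varphi)=\Gamma(\varphi,\cj\varphi)$. We use the following standard facts; see \cite{BGL,Jan,DE}.

\begin{itemize}
\item[(G1)] $\Var_{\mu_N}(\varphi)\le\int\Gamma(\varphi)d\mu_N$, and $\Ent(f\mu_N\,|\,\mu_N)\le\frac12\int f^{-1}\Gamma(f)\,d\mu_N$ for a probability density $f$.

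\item[(G2)] On polynomials of degree at most $m$, the $L^q(\mu_N)$-norms, $1\le q<\infty$, are equivalent, with constants depending only on $m$ and $q$. Such polynomials satisfy $\|\LL\varphi\|_{L^2(\mu_N)}\le m\|\varphi\|_{L^2(\mu_N)}$ and $\int\Gamma(\varphi)d\mu_N\le m\|\varphi\|_{L^2(\mu_N)}^2$. If $m=2$, then $\int\exp(c|\varphi|/\|\varphi\|_{L^2(\mu_N)})d\mu_N\le2$ for an absolute constant $c>0$.

\item[(G3)] A linear combination of monomials $u_nu_m$, $u_n\cj{u_m}$, $\cj{u_n}\,\cj{u_m}$ with $|n|,|m|\sim M$ has $\mu$-variance at most $CM^{-4s}$ times the sum of the squared moduli of its coefficients.

\item[(G4)] $\int\varphi\,d\rho\le\Ent(\rho\,|\,\nu)+\log\int e^\varphi d\nu$. On a Polish space, $\Ent$ is jointly lower semicontinuous for weak convergence.
\end{itemize}

\begin{lemma}\label{LEM:ent}
Let $\nu$ be $\mu$ or $\mu_N$, and let $\ell$ be the projection of $u$ onto a finite, possibly empty, set of frequencies. Suppose that, for fixed $\ell$, the function $q$ is a polynomial of degree at most two in finitely many of the other modes. Set $a(\ell)=\E_\nu[\,|q|^2\,|\,\ell\,]^{1/2}$. Then, for every probability measure $\rho$ and $b>0$,
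\[
\int_{\{a(\ell)\le b\}}|q|\,d\rho\les b\,\big(1+\Ent(\rho\,|\,\nu)\big).
\]
\end{lemma}

\begin{proof}
Let $\varphi=cb^{-1}|q|\ind_{\{a\le b\}}$. Applying (G2) conditionally on $\ell$ gives $\int e^\varphi d\nu\le2$. Now use (G4).
\end{proof}

\section{Proof of the main result}\label{SEC:pf}

Throughout this section and the next, we assume the hypotheses of Theorem \ref{THM:1}. Here we prove the theorem, taking Propositions \ref{PROP:mom}, \ref{PROP:app}, and \ref{PROP:energy} for granted.

\subsection{Truncated dynamics}

Consider the following stochastic differential equation on $E_N$:
\begin{equation}\label{NLSN}
du=\big(i\Delta u-i\Pi_NF(u)-\g u\big)dt+\sqrt{2\g}\,\Lambda^{-s}\Pi_NdW .
\end{equation}
Its generator is $\GG=\A+\g\LL$, where $\A$ is differentiation along the Hamiltonian vector field $i\Delta u-i\Pi_NF(u)$. This vector field is divergence-free and conserves $\|u\|_2$. Hence the formal adjoint of $\GG$ in $L^2(\mu_N)$ is
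\begin{equation}\label{adj}
\GG^*=-\A+\g\LL+Q,\qquad Q(u):=\A\|u\|_{H^s}^2=2\Im\int_{\T^d}F(u)\,\Lambda^{2s}\cj u\,dx .
\end{equation}

\begin{proposition}\label{PROP:mom}
Equation \eqref{NLSN} has a stationary measure $\rho_N$, and $\sup_N\int\nb{u}^qd\rho_N<\infty$ for every $q<\infty$.
\end{proposition}

\begin{proposition}\label{PROP:app}
Equation \eqref{NLS} is globally well-posed in $H^1(\T^d)$ and has exactly one stationary measure $\rho$ there. Moreover, $\rho_N\to\rho$ weakly on $H^1(\T^d)$.
\end{proposition}

Since $\GG$ is elliptic with smooth coefficients, elliptic regularity and the strong maximum principle show that $f_N=d\rho_N/d\mu_N$ is smooth and positive. It satisfies $\GG^*f_N=0$.

\subsection{Energy estimate}

The modified energy will be $\|u\|_{H^s}^2+\sum_{M\le N}R_M(u)$. To state its properties, we introduce the following class.

\begin{definition}\label{DEF:adm}
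Let $\ell=\Pi_{M/(16k)}u$. A real polynomial $q$ on $E_N$ is \emph{$M$-admissible} if, for fixed $\ell$, it has degree at most two in the other modes, and
\[
\E_{\mu_N}[\,q^2\,|\,\ell\,]^{1/2}\les M^{-\frac12}\nb{\ell}^D,\qquad |q(u)|\les M^{2s}\nb{u}^D .
\]
\end{definition}

\begin{proposition}[energy estimate]\label{PROP:energy}
There are real polynomials $Q_M$ and $R_M$ on $E_N$, $1\le M\le N$, of degree at most $2k+2$, such that $Q=\sum_{M\le N}Q_M$ and the following hold.
\begin{itemize}
\item[(i)] $R_M$ and $\LL R_M$ are $M$-admissible, and $|\A R_M|\les M^{2s}\nb{u}^D$.
\item[(ii)] $Q_M+\A R_M=q_M+r_M$, where $q_M$ is $M$-admissible and $|r_M|\les M^{-\dl}\nb{u}^D$.
\end{itemize}
\end{proposition}

\subsection{Weighted Gaussian measures}

For a smooth real function $\Psi$ on $E_N$, \eqref{adj} gives
\begin{equation}\label{Z}
Z_\Psi:=e^{\Psi}\GG^*e^{-\Psi}=Q+\A\Psi+\g\big(\Gamma(\Psi)-\LL\Psi\big).
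\end{equation}
This function measures how far $e^{-\Psi}\mu_N$ is from being stationary.

\begin{proposition}\label{PROP:weight}
There are smooth functions $\Psi=\Psi_N$ such that $\nu_N=e^{-\Psi}\mu_N$ is a probability measure and $\|\Psi\|_{L^\infty}+\|Z_\Psi\|_{L^2(\nu_N)}\les1$.
\end{proposition}

\begin{proof}
Fix a real $\theta\in C_c^\infty(\R)$ with $\theta(y)=y$ for $|y|\le1$. Set
\[
y_M=M^{\frac14}R_M,\qquad \Psi=c_N+\sum_{M\le N}M^{-\frac14}\theta(y_M),
\]
where $c_N$ is the normalizing constant. The sum is uniformly bounded, and hence so is $c_N$. It thus suffices to bound $Z_\Psi$ in $L^2(\mu_N)$. By the chain rule,
\[
Z_\Psi=\g\Gamma(\Psi)+\sum_{M\le N}\Big(q_M+r_M+(\theta'(y_M)-1)\A R_M-\g\theta'(y_M)\LL R_M-\g M^{\frac14}\theta''(y_M)\Gamma(R_M)\Big).
\]
In the rest of the proof, norms are taken with respect to $\mu_N$. All moments of $\nb{u}$ are bounded uniformly in $N$. Proposition \ref{PROP:energy} and (G2) therefore give
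\[
\|q_M\|_{L^2}+\|\LL R_M\|_{L^2}\les M^{-\frac12},\qquad \|r_M\|_{L^2}\les M^{-\dl},\qquad \|\Gamma(R_M)\|_{L^2}\les\|\Gamma(R_M)\|_{L^1}\les M^{-1}.
\]
They also give $\|y_M\|_{L^q}\les_qM^{-1/4}$ for every finite $q$. Taking $q$ large, we obtain
\[
\|(\theta'(y_M)-1)\A R_M\|_{L^2}\les\|\A R_M\|_{L^4}\,\mu_N(|y_M|>1)^{\frac14}\les M^{2s-\frac q{16}}\les M^{-1}.
\]
Finally, $\Gamma(\Psi)^{1/2}\les\sum_M\Gamma(R_M)^{1/2}$, which is bounded in $L^4$. Summing over dyadic $M$ completes the proof.
\end{proof}

\subsection{An entropy identity}

The next lemma plays the part of the change-of-variable formula in the deterministic theory.

\begin{lemma}\label{LEM:id}
Let $\Psi$ be smooth. Suppose that $\nu=e^{-\Psi}\mu_N$ is a probability measure and that $Z=Z_\Psi\in L^1(\nu)$. Let $g=d\rho_N/d\nu$. Then $\int Z\,d\nu=0$, and for $\omega(t)=t^{-j}\ind_{(1/K,K)}(t)$ with $j\in\{1,2\}$ and $K>1$,
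\begin{equation}\label{id}
\g\int\omega(g)\Gamma(g)\,d\nu=\int Z\,\Big(\int_0^gt\,\omega(t)\,dt\Big)d\nu .
\end{equation}
\end{lemma}

\begin{proof}
The formal adjoint of $\GG$ in $L^2(\nu)$ is
\[
\GG^\dagger\varphi=-\A\varphi+\g\LL\varphi-2\g\Gamma(\Psi,\varphi)+Z\varphi ,
\]
and $\GG^\dagger g=0$. First let $\omega\ge0$ be continuous and compactly supported in $(0,\infty)$, and set $\Theta(y)=\int_0^y(y-t)\omega(t)dt$. Then $0\le\Theta(y)\le C_\omega y$, and $y\Theta'(y)-\Theta(y)=\int_0^yt\omega(t)dt$ is bounded. The chain rule gives
\begin{equation}\label{chain}
\GG^\dagger\Theta(g)=\g\,\omega(g)\Gamma(g)-Z\big(g\Theta'(g)-\Theta(g)\big).
\end{equation}
Let $\chi_R=\chi(\|u\|_2^2/R^2)$, where $\chi$ is smooth, non-increasing, equal to $1$ on $[0,1]$, and equal to $0$ on $[2,\infty)$. Conservation of mass gives $\GG\chi_R=\g\LL\chi_R$. This is bounded uniformly in $R\ge1$ and tends to $0$ pointwise as $R\to\infty$. As $g\in L^1(\nu)$, it follows that
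\[
\int\chi_R\,\GG^\dagger\Theta(g)\,d\nu=\int\Theta(g)\,\GG\chi_R\,d\nu\longrightarrow0 .
\]
Hence \eqref{chain} yields \eqref{id}, by monotone convergence on the left and dominated convergence on the right. The functions $\omega$ in the statement are increasing limits of such functions, so \eqref{id} holds for them as well. Lastly, $\int\chi_RZ\,d\nu=\int\GG\chi_R\,d\nu\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}

\emph{Step 1: the entropy of $\rho_N$ relative to $\mu_N$.}
Write $e_N=\Ent(\rho_N\,|\,\mu_N)$. Apply Lemma \ref{LEM:id} with $\Psi=0$ and $j=1$, and let $K\to\infty$. The inner integral in \eqref{id} increases to $f_N$, and $Q\in L^1(\rho_N)$ by Proposition \ref{PROP:mom}. Together with (G1), this gives
\[
2\g e_N\le\g\int\frac{\Gamma(f_N)}{f_N}\,d\mu_N=\int Q\,d\rho_N<\infty .
\]
Since $R_M$ is a polynomial and $\rho_N$ is stationary with finite moments, $\int\GG R_M\,d\rho_N=0$. Adding these identities and using Proposition \ref{PROP:energy}, we get
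\begin{equation}\label{e1}
2\g e_N\le\sum_{M\le N}\int\big(q_M+\g\LL R_M+r_M\big)d\rho_N .
\end{equation}
The terms $r_M$ contribute $O(1)$ in total, by Proposition \ref{PROP:mom}.

Let $q$ be $M$-admissible. On the set $\{\nb{u}^D\le M^{1/4}\}$, its conditional $L^2$-norm is $O(M^{-1/4})$, because $\nb{\ell}\le\nb{u}$. Lemma \ref{LEM:ent} gives
\[
\int|q|\,d\rho_N\les M^{-\frac14}(1+e_N)+M^{2s}\int_{\{\nb{u}^D>M^{1/4}\}}\nb{u}^Dd\rho_N\les M^{-\frac14}(1+e_N),
\]
where the last step uses a high moment from Proposition \ref{PROP:mom}. We use this bound for $M\ge M_0$, and the bound $\int|q|\,d\rho_N\les M^{2s}$ for $M<M_0$. Then \eqref{e1} becomes
\[
2\g e_N\le CM_0^{-\frac14}e_N+C(M_0).
\]
Choosing $M_0$ large, we conclude that $\sup_Ne_N<\infty$.

\medskip
\emph{Step 2: the entropy of $\mu_N$ relative to $\rho_N$.}
Take $\Psi$ and $\nu=\nu_N$ from Proposition \ref{PROP:weight}, and let $g=d\rho_N/d\nu$. For $K>2$, let $\varphi_K$ be $\log g$ truncated to $[-\log K,\log K]$. Lemma \ref{LEM:id} with $j=2$ gives
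\[
\g\int\Gamma(\varphi_K)\,d\nu=\int Z_\Psi\,(\varphi_K+\log K)\,d\nu\le\|Z_\Psi\|_{L^2(\nu)}\Var_\nu(\varphi_K)^{\frac12},
\]
since $Z_\Psi$ has mean zero. As $\Psi$ is bounded, (G1) implies $\Var_\nu(\varphi_K)\les\int\Gamma(\varphi_K)d\nu$. Therefore
\begin{equation}\label{var}
\Var_\nu(\varphi_K)\les1,\qquad\text{uniformly in $K$ and $N$.}
\end{equation}

It remains to bound the mean of $\varphi_K$. Markov's inequality gives $\nu(g\le2)\ge\frac12$. The set $B=\{g\ge\frac12\}$ satisfies $\rho_N(B)\ge\frac12$. Applying (G4) to $\ind_B\log\frac1{\nu(B)}$ and using Step 1, we find
\[
\tfrac12\log\tfrac1{\nu(B)}\le\Ent(\rho_N\,|\,\nu)+\log2\le e_N+\|\Psi\|_{L^\infty}+\log 2\les1 .
\]
So each of the events $\{\varphi_K\le\log2\}$ and $\{\varphi_K\ge-\log2\}$ has $\nu$-probability bounded below. By \eqref{var} and Chebyshev's inequality, the mean of $\varphi_K$ is bounded. Fatou's lemma now gives $\|\log g\|_{L^2(\nu)}\les1$. Since $\log f_N=\log g-\Psi$, we obtain
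\[
\Ent(\mu_N\,|\,\rho_N)=-\int\log f_N\,d\mu_N\les1 .
\]

\medskip
\emph{Step 3: the limit.}
We have $\mu_N\to\mu$ and, by Proposition \ref{PROP:app}, $\rho_N\to\rho$ weakly on $H^1$. By (G4), both $\Ent(\rho\,|\,\mu)$ and $\Ent(\mu\,|\,\rho)$ are finite. In particular, $\rho\ll\mu\ll\rho$. \qed

\begin{proof}[Proof of Corollary \ref{COR:1}]
A Markov kernel maps equivalent measures to equivalent measures. So the evolution of $\mu$ at time $t$ is equivalent to $\rho$, and hence to $\mu$. This is (i).

The relative density of the two laws in (ii) is the conditional $\mu$-expectation of $d\rho/d\mu$ given the modes $|n|>L$. It tends to $1$ in $L^1(\mu)$, by the backward martingale theorem and Kolmogorov's zero-one law.

For (iii), let $a_n=\jb{n}^{2s}\int|u_n|^2d\rho$, which is positive, and finite by Lemma \ref{LEM:ent}. Applying (G4) to $\sum_{|n|\le L}(1-a_n^{-1})\jb{n}^{2s}|u_n|^2$ and letting $L\to\infty$ gives $\sum_n(a_n-1-\log a_n)\le\Ent(\rho\,|\,\mu)$. Hence $a_n\to1$ and $\sum_n(a_n-1)^2<\infty$.
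\end{proof}

\section{On the stationary measures of the truncated dynamics}\label{SEC:app}

This section contains the proofs of Propositions \ref{PROP:mom} and \ref{PROP:app}. Both rest on a contraction estimate for a linear equation with feedback on the low modes (Lemma \ref{LEM:lin}).

\subsection{Function spaces and a priori bounds}

Bourgain and Demeter \cite[Theorem 2.4]{BD} proved that, for $p\ge\frac{2(d+2)}d$ and $\epsilon>0$,
\[
\|S(t)\Pi_Mw\|_{L^p([0,1]\times\T^d)}\les_\epsilon M^{\frac d2-\frac{d+2}p+\epsilon}\|w\|_2 .
\]
Take $p=2k+4$ if $d\le2$, and $p=\frac72$ if $d=3$. Then $p>2k$ and $\frac d2-\frac2p<1$. By Bernstein's inequality, there is $\al\in(0,\frac14)$ such that
\begin{equation}\label{Str}
\|S(t)w\|_{L^p([0,1];C^\al)}\les\|w\|_{H^1}.
\end{equation}
For an interval $I$, let $Y(I)=C(I;H^1)\cap L^p(I;C^\al)$. Solutions to \eqref{NLS} are understood in the mild sense and in this class. We set
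\[
\tn{u}=1+\|u\|_{Y([0,1])}+\|u\|_{C^{1/4}([0,1];H^{-1})},\qquad
\HH(u)=1+\|u\|_{H^1}^2+\frac{\lambda}{k+1}\|u\|_{2k+2}^{2k+2}.
\]
The stochastic convolution
\[
z(t)=\sqrt{2\g}\int_0^te^{-\g(t-t')}S(t-t')\Lambda^{-s}dW(t')
\]
is a centered Gaussian process. Its norms in $C([0,T];H^\s)$ and $C^{1/4}([0,T];H^{-1})$ have finite moments of all orders.

\begin{lemma}\label{LEM:wp}
Let $u^N$ solve \eqref{NLSN} with initial data $u^0\in E_N$. The following hold uniformly in $N$.
\begin{itemize}
\item[(i)] For $q\ge1$, we have $\E\HH(u^N(t))^q\le e^{-\g t}\HH(u^0)^q+C_q$ and $\E\tn{u^N}^q\le C_q\HH(u^0)^{Cq}$.
\item[(ii)] Equation \eqref{NLS} is globally well-posed in $H^1$. If the initial data of $u^N$ converge in $H^1$, then $u^N$ converges almost surely in $C([0,T];H^1)$ to the solution with the limiting data.
\item[(iii)] Given $R,\eta>0$ and a sufficiently large integer $n$, there is $c>0$ such that $\PP(\|u^N(n)\|_{H^1}\le\eta)\ge c$ whenever $\HH(u^0)\le R$.
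\end{itemize}
\end{lemma}

\begin{proof}
We have $\A\HH=0$. Using $L^1\subset H^{-s}$, we also have
\[
\LL\HH\le-2\HH+C\HH^{\frac k{k+1}},\qquad \Gamma(\HH)\le2\|\Lambda^2u+F(u)\|_{H^{-s}}^2\les\HH^{2-\frac1{k+1}} .
\]
Thus $\GG\HH^q\le-\g\HH^q+C_q$. This gives non-explosion and the first bound in (i). The Burkholder--Davis--Gundy inequality then gives
\begin{equation}\label{supH}
\E\sup_{t\le T}\HH(u^N(t))^q\les_{q,T}\HH(u^0)^q .
\end{equation}

The function $y=u^N-\Pi_Nz$ solves
\begin{equation}\label{yeq}
\dt y=(i\Delta-\g)y-i\Pi_NF(y+\Pi_Nz),
\end{equation}
where $N=\infty$ corresponds to \eqref{NLS}. For $|I|\le1$, H\"older's inequality gives
\[
\|F(u)-F(v)\|_{L^1(I;H^1)}\les|I|^{1-\frac{2k}p}\big(\|u\|_{Y(I)}+\|v\|_{Y(I)}\big)^{2k}\|u-v\|_{Y(I)} .
\]
Suppose that $b\ge1$ bounds $\|y(t_0)\|_{H^1}$ and the $C_tH^2$-norm of $z$. By \eqref{Str} and $H^2\subset C^\al$, the Duhamel map of \eqref{yeq} is a contraction on a ball of radius $Cb$ in $Y([t_0,t_0+cb^{-C}])$. The fixed point is Lipschitz in $y(t_0)\in H^1$, in $z\in C_tH^2$, and in an additional forcing term in $L^1_tH^1$. All constants are uniform in $N\le\infty$.

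Summing over such intervals bounds $\|u^N\|_{Y([0,1])}$ by a polynomial in $\|u^N\|_{C_tH^1}$ and $\|z\|_{C_tH^2}$. The same is true of $\|\dt y\|_{L^\infty_tH^{-1}}$, since $\|F(u)\|_2\les\|u\|_{H^1}^{2k+1}$. With \eqref{supH}, this proves the second bound in (i).

Let $u$ be the maximal solution to \eqref{NLS} with the limiting data. On a compact subinterval of its lifespan, $(1-\Pi_N)F(u)\to0$ in $L^1_tH^1$ and $\Pi_Nz\to z$ in $C_tH^2$. The Lipschitz bounds show that $u^N\to u$ in $C_tH^1$ there. By \eqref{supH} and Fatou's lemma, $\|u\|_{H^1}$ cannot blow up in finite time. This proves (ii).

If $z=0$, then $\frac d{dt}\HH\le-2\g(\HH-1)$, so that $\|u^N(n)\|_{H^1}\le\frac\eta2$ for large $n$. By the Lipschitz bounds, $\|u^N(n)\|_{H^1}\le\eta$ if $\|z\|_{C([0,n];H^2)}$ is small in terms of $n,R,\eta$. This event has positive probability, since $z$ is centered Gaussian. This proves (iii).
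\end{proof}

\subsection{A linear estimate}

Set $r=\frac p{2k}>1$ and $\beta=\frac\al{16}$. Consider a real function $V$ and a complex function $G$ on $[0,1]\times\T^d$ such that, for some $K\ge1$ and all $\tau\in(0,1)$,
\begin{equation}\label{VG}
\|V\|_{L^r_tL^\infty_x}+\|G\|_{L^r_tL^\infty_x}+\|G\|_{L^\infty_tL^2_x}\le K,\qquad
\int_0^{1-\tau}\|G(t+\tau)-G(t)\|_\infty\,dt\le K\tau^\beta .
\end{equation}
If $V$ and $G$ are fixed homogeneous polynomials of degree $2k$ in $u,\cj u,v,\cj v$, then \eqref{VG} holds with
\begin{equation}\label{K}
K=C(\tn{u}+\tn{v})^{2k}.
\end{equation}
The first bound follows from H\"older's and Sobolev's inequalities. For the second, use $\|w\|_\infty\les L^{-\al}\|w\|_{C^\al}+L^3\|w\|_{H^{-1}}$ with $L=\tau^{-1/16}$. This gives $\|u(\cdot+\tau)-u\|_{L^p_tL^\infty_x}\les\tau^\beta\tn{u}$, and H\"older's inequality applies again.

\begin{lemma}\label{LEM:lin}
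There is $C_0>0$ with the following property. Assume \eqref{VG}, and let $L\ge(2K)^{C_0}$ and $\kappa=L^{d+1}$. If $w$ is an $E_N$-valued solution to
\begin{equation}\label{lin}
\dt w=(i\Delta-\g)w-i\Pi_N(Vw+G\cj w)-\kappa\Pi_Lw
\end{equation}
on $[t_0,t_1]\subset[0,1]$, then $\|w(t)\|_2\le e^{\frac\g4-\g(t-t_0)}\|w(t_0)\|_2$ on this interval.
\end{lemma}

\begin{proof}
Replacing $w$ by $e^{\g(t-t_0)}w$ removes the damping term. Put $X=\sup_{[t_0,t_1]}\|w\|_2$, $w^\flat=\Pi_Lw$, and $w^\sharp=w-w^\flat$. Since $V$ is real,
\[
\frac d{dt}\|w\|_2^2=-2\kappa\|w^\flat\|_2^2+2\Im\int G\cj w^{\,2}dx .
\]
By Bernstein's inequality, replacing $w$ by $w^\sharp$ in the last term costs at most
\[
CKL^{\frac d2}\|w^\flat\|_2X\le2\kappa\|w^\flat\|_2^2+CK^2L^{-1}X^2 .
\]

It remains to estimate $\int_{t_0}^t\int G\,\cj{w^\sharp}^{\,2}dx\,dt'$. Divide $[0,1]$ into equal intervals $I_j$ of length $\tau\sim L^{-1/4}$, and let $G^j$ be the mean of $G$ over $I_j$. By \eqref{VG}, replacing $G$ by $G^j$ on each $I_j$ costs $O(K\tau^\beta X^2)$ in total. Let $a_j$ be the left endpoint of $I_j\cap[t_0,t]$, and let $\phi=w^\sharp(a_j)$. On this interval, Duhamel's formula gives
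\[
\|w^\sharp(t')-S(t'-a_j)\phi\|_2\le K\tau^{1-\frac1r}X .
\]
As $\sum_j\tau\|G^j\|_\infty\le K$, replacing $w^\sharp$ by these free evolutions costs $O(K^2\tau^{1-1/r}X^2)$ in total. The time integral can now be computed. Each interval contributes at most
\[
2\sum_{|n|,|m|>L}\frac{|G^j_{n+m}||\phi_n||\phi_m|}{|n|^2+|m|^2}
\le2X^2\|G^j\|_2\Big(\sum_{|n|>L}|n|^{-4}\Big)^{\frac12}\les KL^{-\frac12}X^2,
\]
by the Cauchy--Schwarz inequality and $d\le3$. There are $O(L^{1/4})$ intervals. Altogether,
\[
X^2\le\|w(t_0)\|_2^2+CK^2L^{-c}X^2
\]
for some $c>0$. If $C_0$ is large, then $CK^2L^{-c}\le1-e^{-\g/2}$, and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:mom}}

Lemma \ref{LEM:wp}\,(i) and the Krylov--Bogoliubov argument give a stationary measure $\rho_N$ with
\begin{equation}\label{Hmom}
\sup_N\int\HH^qd\rho_N<\infty\qquad\text{for all }q<\infty .
\end{equation}

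To reach $H^\s$, we use the paralinearization
\begin{equation}\label{para}
\Lambda^\s F(u)=V\Lambda^\s u+G\,\cj{\Lambda^\s u}+\mathcal E,\qquad \|\mathcal E\|_2\les\|u\|_{C^\al}^{2k}\|u\|_{H^{\s-\al/2}},
\end{equation}
where $V=\lambda(k+1)|u|^{2k}$ and $G=\lambda k|u|^{2k-2}u^2$. To verify it, write $ab=T_ab+T_ba+\mathcal R(a,b)$ in Bony's decomposition. The operators
\[
\mathcal R(a,\cdot):H^{\s-\al}\to H^\s,\qquad[\Lambda^\s,T_a]:H^{\s-\al}\to L^2,\qquad a-T_a:H^{-\al/2}\to L^2
\]
have norms $O(\|a\|_{C^\al})$; see \cite[Chapter 2]{BCD} and \cite[Chapter 6]{Met}. Hence
\[
\|\Lambda^\s(ab)-a\Lambda^\s b-b\Lambda^\s a\|_2\les\|a\|_{C^\al}\|b\|_{H^{\s-\al/2}}+\|b\|_{C^\al}\|a\|_{H^{\s-\al/2}} .
\]
Induction on the number of factors, with the tame product estimate, gives \eqref{para}.

Let $u$ solve \eqref{NLSN}. We argue pathwise on $[0,1]$, with
\[
K=C\big(\tn{u}+\|z\|_{C([0,1];H^\s)}\big)^{2k},\qquad L=(2K)^{C_0},\qquad\kappa=L^{d+1}.
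\]
By \eqref{yeq} and \eqref{para}, the function $w=\Lambda^\s(u-\Pi_Nz)$ solves \eqref{lin} with the additional forcing term
\[
\mathcal F=\kappa\Pi_Lw-i\Pi_N\big(V\Lambda^\s\Pi_Nz+G\,\cj{\Lambda^\s\Pi_Nz}+\mathcal E\big).
\]
Let $X=\sup_{[0,1]}e^{\g t}\|w(t)\|_2$. We have $\|\Pi_Lw\|_2\les L^\s K$. Interpolating $H^{\s-\al/2}$ between $L^2$ and $H^\s$ and using Young's inequality, we get $\|\mathcal F\|_{L^1_tL^2_x}\le\eta X+C_\eta K^C$ for any $\eta>0$. Lemma \ref{LEM:lin} and Duhamel's formula yield
\[
X\le e^{\frac\g4}\|w(0)\|_2+e^{2\g}\big(\eta X+C_\eta K^C\big).
\]
For small $\eta$, it follows that
\[
\|u(1)\|_{H^\s}\le e^{-\frac\g2}\|u(0)\|_{H^\s}+CK^C .
\]
Now let $u(0)$ have law $\rho_N$. All moments of $K$ are bounded uniformly in $N$, by \eqref{Hmom} and Lemma \ref{LEM:wp}\,(i). The variables $\|u(1)\|_{H^\s}$ and $\|u(0)\|_{H^\s}$ have the same law, and their moments are finite for fixed $N$. Taking $L^q(\PP)$-norms in the last inequality proves the proposition. \qed

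\subsection{Proof of Proposition \ref{PROP:app}}

Let $P^N_t$ and $P_t$ be the transition kernels of \eqref{NLSN} and \eqref{NLS}. As in \cite{KS}, we use a control whose strength depends on the distance between the initial data.

\begin{lemma}\label{LEM:coup}
There is $q_0\ge1$ such that, for $u^0,v^0\in E_N$ and $a=\|u^0-v^0\|_2$, the measures $P^N_1(u^0,\cdot)$ and $P^N_1(v^0,\cdot)$ have a coupling $(\xi,\xi')$ with
\[
\PP\big(\|\xi-\xi'\|_2>e^{-\frac\g2}a\big)\les a^{\frac12}\big(\HH(u^0)^{q_0}+\HH(v^0)^{q_0}\big).
\]
\end{lemma}

\begin{proof}
We may assume that $a>0$ is small. Put $L=a^{-1/(2s+2d+2)}$ and $\kappa=L^{d+1}$. Let $u$ solve \eqref{NLSN} with data $u^0$. Let $v$ solve it with data $v^0$, the same noise, and the additional drift $-\kappa\Pi_L\pi(v-u)$, where $\pi$ is the radial retraction onto the $L^2$-ball of radius $e^\g a$. This drift is Lipschitz, and its $H^s$-norm is $O(\kappa L^sa)=O(a^{1/2})$. By Girsanov's theorem and Pinsker's inequality, the law of the path $v|_{[0,1]}$ is within $O(a^{1/2})$, in total variation, of that of the uncontrolled solution with data $v^0$.

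Write $w=v-u$ and $F(v)-F(u)=Vw+G\cj w$, where
\[
V=\int_0^1\partial_zF(u+yw)\,dy,\qquad G=\int_0^1\partial_{\bar z}F(u+yw)\,dy .
\]
Then $V$ is real, and $w$ solves \eqref{lin} as long as $\|w\|_2\le e^\g a$. Let $K$ be given by \eqref{K}. On the event $\{(2K)^{C_0}\le L\}$, Lemma \ref{LEM:lin} shows that $\|w\|_2$ never reaches $e^\g a$ on $[0,1]$ and that $\|w(1)\|_2\le e^{-\g/2}a$.

Off this event, $\tn{u}$ or $\tn{v}$ exceeds $ca^{-c}$ for some $c>0$. By Lemma \ref{LEM:wp}\,(i) with a large $q$ and the total variation bound, this has probability $O(a^{1/2}(\HH(u^0)^{q_0}+\HH(v^0)^{q_0}))$. Finally, take $\xi=u(1)$, and let $\xi'$ have law $P_1^N(v^0,\cdot)$ and be maximally coupled to $v(1)$.
\end{proof}

We now follow the proof of the weak Harris theorem \cite[Theorem 4.8]{HMS}, checking that the constants do not depend on $N$. Let $U=\HH^{q_0}+c_0$, with $c_0$ so large that $P_1^NU\le e^{\g/8}U$. Define
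\[
\dd(u,v)=\min\big\{1,\ C_1\|u-v\|_2^{1/2}\big(U(u)+U(v)\big)\big\},
\]
and let $\TT_n(u,v)$ be the minimal expectation of $\dd$ over couplings of $P^N_n(u,\cdot)$ and $P^N_n(v,\cdot)$. If $\dd(u,v)<1$, Lemma \ref{LEM:coup} gives
\[
\TT_1(u,v)\le\big(CC_1^{-1}+e^{-\frac\g8}\big)\dd(u,v)=:\vartheta\,\dd(u,v).
\]
Fix $C_1\ge1$ so that $\vartheta<1$. Then $\TT_1\le\dd$ everywhere, and hence $\TT_n\le\TT_1$ for all $n\geq 1$.

By Lemma \ref{LEM:wp}\,(i), there is $C_2$ with $P^N_n\HH\le\frac14\HH+C_2$ for all large $n$. Choose $\eta$ so that $\dd\le\frac12$ on the $H^1$-ball of radius $\eta$. Apply Lemma \ref{LEM:wp}\,(iii) to two independent solutions. This gives a large $n$ and $c>0$ such that $\TT_n(u,v)\le1-c$ whenever $\Sigma:=\HH(u)+\HH(v)\le8C_2$.

Let $\dd_b=(\dd\,(1+b\Sigma))^{1/2}$ for $b>0$. By the Cauchy--Schwarz inequality, some coupling at time $n$ has expected $\dd_b$-cost at most
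\[
\big(\TT_n(u,v)\,(1+\tfrac b4\Sigma+2bC_2)\big)^{\frac12}.
\]
The square of the ratio of this quantity to $\dd_b(u,v)$ is at most
\[
\begin{cases}
\vartheta(1+2bC_2),&\text{if }\dd(u,v)<1,\\
(1-c)(1+2bC_2),&\text{if }\dd(u,v)=1\text{ and }\Sigma\le8C_2,\\
(1+4bC_2)/(1+8bC_2),&\text{if }\dd(u,v)=1\text{ and }\Sigma>8C_2.
\end{cases}
\]
For small $b$, these three numbers are less than $1$. Note that $\dd_b(u,v)\ge\min(1,\|u-v\|_2)$. We iterate the contraction and integrate in $v$ against $\rho_N$. Thus there is $\vartheta_0<1$ such that, for every bounded Lipschitz function $\varphi$ on $L^2$,
\begin{equation}\label{mix}
\Big|P^N_{jn}\varphi(u)-\int\varphi\,d\rho_N\Big|\le C_\varphi\,\vartheta_0^{\,j}\,\HH(u)^{\frac12},\qquad j\in\N,\ u\in E_N,
\end{equation}
uniformly in $N$.

By Proposition \ref{PROP:mom}, the measures $\rho_N$ are tight on $H^1$. Let $\rho$ be a subsequential limit. It is stationary for \eqref{NLS}, by Lemma \ref{LEM:wp}\,(ii) and Skorokhod's representation theorem. Apply \eqref{mix} to $\Pi_Nu$ and let $N\to\infty$ along the subsequence. We find that $P_{jn}\varphi(u)\to\int\varphi\,d\rho$ as $j\to\infty$, for every $u\in H^1$. By dominated convergence, every stationary measure on $H^1$ equals $\rho$. In particular, the whole sequence $\rho_N$ converges. \qed

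\section{Normal form reductions}\label{SEC:NF}

In this section, we prove Proposition \ref{PROP:energy} and then Theorem \ref{THM:2}. Both proofs linearize the nonlinearity around the low modes.

\subsection{Frequency decomposition}

This subsection applies in every dimension. Fix $M$, and set
\[
\ell=\Pi_{M/(16k)}u,\qquad h=u-\ell,\qquad V=\lambda(k+1)|\ell|^{2k},\qquad G=\lambda k|\ell|^{2k-2}\ell^2 .
\]
The frequencies of $V$ and $G$ are at most $\frac M8$, and those of $F(\ell)$ are less than $\frac M4$. Since $\s>\frac d2$,
\begin{equation}\label{basic}
\|h\|_2\les M^{-\s}\nb{u},\qquad\|h\|_\infty\les M^{\frac d2-\s}\nb{u},\qquad\sum_n\big(|V_n|+|G_n|\big)\les\nb{\ell}^{2k}.
\end{equation}
Taylor's formula gives the pointwise bound
\begin{equation}\label{Tay}
|F(u)-F(\ell)-Vh-G\cj h|\les\nb{u}^{2k-1}|h|^2 .
\end{equation}
In particular, if
\[
\zeta_m:=(Vh+G\cj h)_m=\sum_{|j|>M/(16k)}\big(V_{m-j}u_j+G_{m+j}\cj{u_j}\big),
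\]
then
\begin{equation}\label{zeta}
\Big(\sum_{|m|>M/4}|F(u)_m-\zeta_m|^2\Big)^{\frac12}\les M^{\frac d2-2\s}\nb{u}^{2k+1}.
\end{equation}
We call a term \emph{negligible} if it is $O(M^{-\dl}\nb{u}^D)$. Recall that $-\dl=2s-3\s+\frac d2$.

With $Q$ given by the integral in \eqref{adj}, define
\[
Q_M(u)=Q(\Pi_Mu)-Q(\Pi_{M/2}u).
\]
Since $Q$ vanishes on constants, $Q=\sum_{M\le N}Q_M$ on $E_N$. Clearly $|Q_M|\les M^{2s}\nb{u}^D$. Let
\[
\mathcal D_M=\big\{(n,m):\tfrac M2<\max(|n|,|m|)\le M\big\},\qquad p^-_{nm}=V_{m-n}u_n\cj{u_m},\qquad p^+_{nm}=G_{n+m}\cj{u_n}\,\cj{u_m}.
\]
If $(n,m)\in\mathcal D_M$ and $p^\pm_{nm}\ne0$, then $|n|,|m|>\frac M4$. So $u_n$ and $u_m$ are modes of $h$.

\begin{lemma}\label{LEM:Q}
Up to a negligible term, $Q_M$ equals
\[
Q_M^0:=\sum_{\pm}\sum_{(n,m)\in\mathcal D_M}\big(\jb{m}^{2s}\pm\jb{n}^{2s}\big)\Im p^\pm_{nm}.
\]
\end{lemma}

\begin{proof}
Let $K\in\{\frac M2,M\}$ and $h_K=\Pi_Kh$. The bounds \eqref{basic} and \eqref{Tay} also hold for $\Pi_Ku=\ell+h_K$. In $Q(\Pi_Ku)$, replace $F(\ell+h_K)$ by $F(\ell)+Vh_K+G\cj{h_K}$. The error is at most
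\[
C\nb{u}^{2k-1}\|h_K\|_2^2\,\|\Lambda^{2s}\Pi_Ku\|_\infty\les M^{-2\s}M^{2s-\s+\frac d2}\nb{u}^{2k+2},
\]
which is negligible. The term
\[
2\Im\int\Big(F(\ell)\Lambda^{2s}(\cj\ell+\cj{h_K})+(Vh_K+G\cj{h_K})\Lambda^{2s}\cj\ell\Big)dx
\]
involves only modes below $\frac M4$, so it is the same for both values of $K$. What remains is $2\Im\int(Vh_K+G\cj{h_K})\Lambda^{2s}\cj{h_K}\,dx$. The difference of its two values is
\[
2\Im\sum_{(n,m)\in\mathcal D_M}\jb{m}^{2s}\big(p^-_{nm}+p^+_{nm}\big).
\]
Symmetrizing with $p^-_{mn}=\cj{p^-_{nm}}$ and $p^+_{mn}=p^+_{nm}$ gives $Q_M^0$.
\end{proof}

\subsection{The correction terms}

From now until the end of Subsection \ref{SUB:en}, we assume that $d\le3$. For $(n,m)\in\mathcal D_M$, set
\[
b^\pm_{nm}=\frac{\jb{m}^{2s}\pm\jb{n}^{2s}}{\jb{m}^2\pm\jb{n}^2},
\]
with the convention that $b^-_{nm}=0$ if $|n|=|m|$. Set $b^\pm_{nm}=0$ off $\mathcal D_M$. These coefficients are real and symmetric, and $|b^\pm_{nm}|\les M^{2s-2}$ by the mean value theorem. For a real function $\mathsf V$ and a complex function $\mathsf G$ with frequencies at most $\frac M8$, let
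\[
B[\mathsf V,\mathsf G]=\Re\sum_{n,m}\Big(b^-_{nm}\mathsf V_{m-n}u_n\cj{u_m}+b^+_{nm}\mathsf G_{n+m}\cj{u_n}\,\cj{u_m}\Big).
\]
The correction term is
\begin{equation}\label{R}
R_M=B[V,G].
\end{equation}

\begin{lemma}\label{LEM:B}
We have $|B[\mathsf V,\mathsf G]|\les M^{2s-2-2\s+\frac d2}(\|\mathsf V\|_2+\|\mathsf G\|_2)\nb{u}^2$. If $\mathsf V$ and $\mathsf G$ are polynomial functions of $\ell$ with $\|\mathsf V\|_2+\|\mathsf G\|_2\les\nb{\ell}^{4k}$, then $B[\mathsf V,\mathsf G]$ is $M$-admissible.
\end{lemma}

\begin{proof}
The first claim follows from Young's inequality, \eqref{basic}, and $\sum_n|\mathsf V_n|\les M^{d/2}\|\mathsf V\|_2$, together with the same bound for $\mathsf G$. For the second, the conditional mean given $\ell$ vanishes, because $b^-_{nn}=0$ and $\E_\mu[u_nu_m]=0$. By (G3), the conditional variance is at most
\[
CM^{-4s}M^{4s-4}M^d\big(\|\mathsf V\|_2^2+\|\mathsf G\|_2^2\big)\les M^{-1}\nb{\ell}^{8k}.\qedhere
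\]
\end{proof}

\subsection{Proof of Proposition \ref{PROP:energy}}\label{SUB:en}

Lemma \ref{LEM:B} shows that $R_M$ is $M$-admissible. The operator $\LL$ is the sum of an operator in $\ell$ and an operator in $h$. Since $b^-_{nn}=0$, the latter multiplies $R_M$ by $-2$. Hence
\[
\LL R_M=B[\LL V-2V,\ \LL G-2G].
\]
At each point $x$, the quantities $\LL V$ and $\LL G$ are polynomials of degree $2k$ in $\ell(x)$ and $\cj{\ell(x)}$. Their coefficients are bounded, because $\sum_n\jb{n}^{-2s}<\infty$. So $\LL R_M$ is $M$-admissible as well.

We turn to $\A R_M$. As $R_M$ is invariant under $u\mapsto e^{i\theta}u$, we may differentiate it along $-i\Lambda^2u-i\Pi_NF(u)$. There are three contributions.

\smallskip\noindent
$\bullet$ \textbf{The linear flow of $h$.}
Along $\dot u_n=-i\jb{n}^2u_n$, with $V$ and $G$ frozen, we have $\dot p^\pm_{nm}=i(\jb{m}^2\pm\jb{n}^2)p^\pm_{nm}$. By the choice of $b^\pm$, this contribution is exactly $-Q_M^0$. It cancels $Q_M$ up to a negligible term, by Lemma \ref{LEM:Q}.

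\smallskip\noindent
$\bullet$ \textbf{The flow of $\ell$.}
The velocity of $\ell$ is $\dot\ell_1+\dot\ell_2$, where
\[
\dot\ell_1=-i\Lambda^2\ell-i\Pi_{M/(16k)}F(\ell),\qquad\dot\ell_2=-i\Pi_{M/(16k)}\big(F(u)-F(\ell)\big).
\]
The contribution of $\dot\ell_j$ is $B[\dot V,\dot G]$, where $\dot V$ and $\dot G$ are the derivatives of $V$ and $G$ in the direction $\dot\ell_j$. They satisfy $\|\dot V\|_2+\|\dot G\|_2\les\nb{\ell}^{2k-1}\|\dot\ell_j\|_2$. Now $\dot\ell_1$ depends only on $\ell$, and $\|\dot\ell_1\|_2\les\nb{\ell}^{2k+1}$ since $\s\ge2$. Also, $\|\dot\ell_2\|_2\les M^{-\s}\nb{u}^{2k+1}$. By Lemma \ref{LEM:B}, the first contribution is $M$-admissible and the second is negligible.

\smallskip\noindent
$\bullet$ \textbf{The nonlinear flow of $h$.}
For $|m|>M/(16k)$, let
\[
\xi_m=\bar\partial_mR_M=\sum_n\big(b^-_{nm}V_{m-n}u_n+b^+_{nm}G_{n+m}\cj{u_n}\big).
\]
This vanishes unless $\frac M4<|m|\le M$. Since $M\le N$, the contribution is $2\Im\sum_mF(u)_m\cj{\xi_m}$. By \eqref{basic}, $\|\xi\|_{\ell^2}\les M^{2s-2-\s}\nb{u}^{2k+1}$. So, by \eqref{zeta}, the contribution equals
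\[
q:=2\Im\sum_m\zeta_m\cj{\xi_m}
\]
up to a negligible term.

For fixed $\ell$, this is a quadratic form in the modes $\frac M8<|j|\le2M$. Since $\E_\mu[u_ju_n]=0$,
\[
\E_{\mu_N}\big[\zeta_m\cj{\xi_m}\,\big|\,\ell\,\big]=\sum_n\jb{n}^{-2s}\big(b^-_{nm}|V_{m-n}|^2+b^+_{nm}|G_{n+m}|^2\big).
\]
This number is real, and therefore
\begin{equation}\label{cancel}
\E_{\mu_N}[\,q\,|\,\ell\,]=0 .
\end{equation}
The coefficients of $q$ with indices $(j,n)$ are bounded by
\[
CM^{2s-2}\sum_m\big(|V_{m-j}|+|G_{m+j}|\big)\big(|V_{m-n}|+|G_{m+n}|\big).
\]
For fixed $n$, the $\ell^2_j$-norm of this expression is $O(M^{2s-2}\nb{\ell}^{4k})$, by \eqref{basic}. There are $O(M^d)$ values of $n$. Hence (G3) and \eqref{cancel} give
\[
\E_{\mu_N}[\,q^2\,|\,\ell\,]\les M^{d-4}\nb{\ell}^{8k}\le M^{-1}\nb{\ell}^{8k}.
\]
Also $|q|\les\|\zeta\|_{\ell^2}\|\xi\|_{\ell^2}\les M^{2s}\nb{u}^D$. Thus $q$ is $M$-admissible.

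\smallskip
Adding the three contributions proves (ii). The bound on $\A R_M$ in (i) follows from (ii) and $|Q_M|\les M^{2s}\nb{u}^D$. \qed

\subsection{Proof of Theorem \ref{THM:2}}

Let $d\ge4$, and suppose that $\Ent(\rho\,|\,\mu)<\infty$. We use $\A$, $\LL$, $\Gamma$, and $\GG$ with $N=\infty$. Define
\[
a_J=\sum_{0<|n|\le J}\jb{n}^{-4},\qquad X_J(u)=\frac1{a_J}\sum_{0<|n|\le J}\jb{n}^{2s-4}u_nu_{-n},\qquad
G_*(u)=\lambda k\int_{\T^d}|u|^{2k-2}u^2dx .
\]
Since $d\ge4$, we have $a_J\sim\sum_{M\le J}M^{d-4}\to\infty$. Fix a non-negative $\chi\in C_c^\infty(\R)$, and let
\[
\varphi(u)=\chi\big(\|u\|_{H^\s}^2\big)\,\cj{G_*(u)} .
\]

For the stationary solution $u$, the process $S(-t)u(t)$ is a semimartingale in $H^\s$, and $u(t)$ is a semimartingale in the algebra $H^{\s-2}$. So It\^o's formula applies to $\varphi X_J$. The dispersion does not contribute to the differential of $\|u\|_{H^\s}^2$, and $F$ is bounded on balls of $H^\s$. Hence $\varphi$, $\GG\varphi$, and $\Gamma(\varphi)$ are bounded and have bounded support in $H^\s$. Stationarity gives
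\begin{equation}\label{stat}
0=\int\Big(\varphi\,\GG X_J+X_J\,\GG\varphi+2\g\,\Gamma(\varphi,X_J)\Big)d\rho .
\end{equation}

We have
\begin{equation}\label{GX}
\GG X_J=-2\g X_J-\frac{2i}{a_J}\sum_{0<|n|\le J}|n|^2\jb{n}^{2s-4}u_nu_{-n}-\frac{2i}{a_J}\sum_{0<|n|\le J}\jb{n}^{2s-4}F(u)_nu_{-n}.
\end{equation}
The first two terms are centered quadratic polynomials with $L^2(\mu)$-norm $O(a_J^{-1/2})$. By Lemma \ref{LEM:ent}, they tend to $0$ in $L^1(\rho)$. The same lemma gives $\jb{n}^{2s}\int|u_n|^2d\rho\les1$, so that
\[
\int\Gamma(X_J)\,d\rho\les a_J^{-2}\sum_{0<|n|\le J}\jb{n}^{-8}\le a_J^{-1}\longrightarrow0 .
\]
Thus only the last term in \eqref{GX} can contribute to the limit of \eqref{stat}.

Split that sum into the blocks $\frac M2<|n|\le M$, and work on the support of $\varphi$, where $\nb{u}\les1$. By \eqref{zeta}, replacing $F(u)_n$ by $\zeta_n$ changes a block by $O(M^{-4-\dl})$. Moreover, $\E_\mu[\zeta_nu_{-n}\,|\,\ell\,]=G_*(\ell)\jb{n}^{-2s}$. Therefore
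\[
\sum_{M/2<|n|\le M}\jb{n}^{2s-4}\zeta_nu_{-n}=G_*(\ell)\sum_{M/2<|n|\le M}\jb{n}^{-4}+\widetilde q_M,
\]
where $\widetilde q_M$ is, conditionally on $\ell$, a centered polynomial of degree two. By (G3) and \eqref{basic}, its conditional $L^2(\mu)$-norm is $O(M^{\frac d2-4}\nb{\ell}^{2k})$. Lemma \ref{LEM:ent} then gives
\[
\sum_{M\le J}\int|\varphi\,\widetilde q_M|\,d\rho\les\sum_{M\le J}M^{\frac d2-4}=o(a_J).
\]
Finally, $G_*(\ell)\to G_*(u)$ as $M\to\infty$, uniformly on the support of $\varphi$. Letting $J\to\infty$ in \eqref{stat}, we obtain
\[
\int\chi\big(\|u\|_{H^\s}^2\big)\,|G_*(u)|^2d\rho=0 .
\]
As $\chi$ is arbitrary, $G_*=0$ $\rho$-almost surely. On the other hand, when all the other modes are fixed, $G_*$ is a polynomial in the zero mode $u_0$ and its conjugate, with leading term $\lambda k|u_0|^{2k-2}u_0^2$. Hence $\mu(G_*=0)=0$. This contradicts $\rho\ll\mu$ and proves Theorem \ref{THM:2}. \qed

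\end{document}
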